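\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate,tikz,hyperref}
\usepackage[margin=3cm]{geometry}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innerthm}{Theorem}
\newenvironment{introthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Gonality and Stability of Canonical Normal Bundles}
\author{Claude}
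\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the normal bundle of a general complex canonical curve of genus $g\geq 4$ and gonality $k$ is stable if and only if $k\geq 5$. The essential case is that of pentagonal curves. We degenerate them to a rational curve with pentagons of lines attached, whose linear geometry is described by the cographic matroid of the dual graph. On this curve, stability reduces to Hermite interpolation in degrees five and six.
\end{abstract}

\maketitle

\section{Introduction}

Normal bundles of curves with general moduli have been studied intensively, and their stability is understood in many cases \cite{CLV22,CLV26a,CLV26b}. Much less is known once the curve carries a special linear series. Here we treat canonical curves with a pencil of prescribed degree, using the combinatorics of curves built from lines.

In \cite{AFO16}, Aprodu, Farkas and Ortega show that the normal bundle $N_C$ of a canonical curve of genus $7$ is stable exactly when $C$ has no pencil of degree at most $4$. They conjecture stability for the general curve of genus $g\geq7$, and they ask what becomes of their description of the unstable locus in higher genus. Bruns \cite{Bru17} proved the conjecture for $g=8$. Coskun, Larson and Vogt \cite{CLV26a} proved semistability for the general curve of genus $g\geq 7$, and hence stability when $g\equiv1,3 \pmod 6$.

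The problem of determining the unstable locus is posed again in \cite[Section~5]{CLV26b}. Its first case is to decide which gonality strata lie in this locus. For trigonal and tetragonal curves, the scroll swept out by the pencil prevents stability; see \cite{AFO16} and the work of Fontana \cite{Fon25a,Fon25b}. Results on the general curve give no information about the intermediate strata. For instance, the pentagonal locus has codimension $g-8$ in $\cM_g$ when $g\geq 9$. We settle the question for all strata in all genera.

\begin{introthm}{\ref{thm:main}}
Let $g\geq4$ and $3\leq k\leq\lfloor (g+3)/2\rfloor$. The normal bundle of a general canonical curve of genus $g$ and gonality $k$ is stable if and only if $k\geq5$.
\end{introthm}

Stability is an open condition, so the case $k=5$ implies all cases with larger $k$. The weakest of these, with $k$ maximal, is the conjecture of \cite{AFO16}.

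Our setting is related to the work of Geiger, K\"uhn and Vlad \cite{GKV23} on the graph curves of Bayer and Eisenbud \cite{BE91}. They describe hyperplane sections of a graph curve through one submodular function: the lines indexed by a vertex set $A$ span a space whose dimension is the cographic rank of the edges meeting $A$. We use the same function to record the dimensions of spans of lines in Lemma~\ref{lem:rank}~(a), and we allow one vertex of high valence, which carries the pencil. For $g\geq10$ this leads to an explicit nodal curve $C_g$. It consists of a rational curve with pentagons of lines attached along fibers of $t\mapsto t^5$.

\begin{introthm}{\ref{thm:pentagons}}
For every $g\geq 10$, the normal bundle of the canonically embedded nodal curve $C_g$ is stable.
\end{introthm}

Several ingredients have precedents. Graph curves were applied to the closely related Wahl map in \cite{CHM88}. The degeneration in \cite{CLV26a} is an elliptic normal curve together with a rational curve through a hyperplane section, and our curve of genus $9$ is a specialization of it. The description of normal bundles at nodes goes back to \cite{HH85}, our notion of stability on nodal curves is that of \cite{CLV22}, and the reduction to Galois-invariant subsheaves is a standard device \cite[Chapter~1]{HL10}.

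We do not determine the whole unstable locus, and Remark~\ref{rem:double} shows that gonality alone cannot describe it. It would be interesting to know which special pentagonal curves belong to it, and whether Theorem~\ref{thm:main} holds in positive characteristic.

Section~\ref{sec:graphs} introduces our degenerate curves and their normal bundles. Section~\ref{sec:hub} computes twisted conormal sections on the central component of $C_g$. Section~\ref{sec:stability} uses these computations to prove stability, and treats genus $9$ separately. Section~\ref{sec:smooth} passes to smooth curves.

\section{Graphs and Canonical Curves}\label{sec:graphs}

We work over $\C$, and $\P(V)$ is the space of lines in $V$. For a point $x$ of a curve in $\P(V)$, we write $\TT_x\subseteq V$ for the cone over the embedded tangent space. It has dimension $2$ at a smooth point and dimension $3$ at a node.

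\subsection{Hub Curves}

\begin{definition}
A \emph{hub graph} consists of a non-empty disjoint union of odd cycles of length at least $5$, called the \emph{rim}, and one more vertex, the \emph{hub}. The hub is joined to every rim vertex by a \emph{spoke} and carries $\gamma\geq0$ loops. A \emph{hub curve} is a nodal curve with rational components whose dual graph is a hub graph.
\end{definition}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.6]
\coordinate (h) at (0,0);
\foreach \sh/\ang in {-4/18,4/198}{
 \begin{scope}[xshift=\sh cm]
 \foreach \k in {0,...,4}{
  \draw[gray] (h)--({\ang+72*\k}:1.5);
  \draw[thick] ({\ang+72*\k}:1.5)--({\ang+72*\k+72}:1.5);
  \fill ({\ang+72*\k}:1.5) circle (3.5pt);}
 \end{scope}}
\draw (h) .. controls (-1.2,2) and (1.2,2) .. (h);
\fill (h) circle (5pt);
\end{tikzpicture}
\caption{The dual graph of $C_{11}$.}
\end{figure}

Fix a hub curve $C$ with $n$ rim vertices. Its genus is $g=n+\gamma$. By \cite[Theorem~3.6]{CFHR99}, a nodal curve of genus at least $2$ with $3$-edge-connected dual graph has very ample dualizing sheaf, unless it admits a finite map of degree $2$ to $\P^1$. Hence $C$ embeds in $\P(V)$, where $V=H^0(C,\omega_C)^\vee$. The component $L_v$ of a rim vertex $v$ becomes a line.

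Let $\bar R$ be the hub component and $R=\P^1$ its normalization. The spoke at $v$ gives a point $a_v\in R$, and a loop $w$ gives two points $b_w,b_w'\in R$. We choose the coordinate so that these points are finite, and we put $\pi_w(u)=(u-b_w)(u-b'_w)$.

Within one rim cycle we number the vertices cyclically. Let $e_i\in V$ be the residue, taken on $L_i$, at the node $L_i\cap L_{i+1}$. The residue on $R$ at $a_i$ is then $s_i=e_i-e_{i-1}$. We also write $e_i$ and $s_i$ for the corresponding nodes. A differential $\eta\in V^\vee$ restricts to $R$ as
\begin{equation}\label{eq:restriction}
\Big(\sum_v\frac{s_v(\eta)}{u-a_v}+\sum_w\frac{f_w(\eta)}{\pi_w(u)}\Big)\,du ,
\end{equation}
where $f_w\in V$ is a non-zero multiple of the residue at $b_w$. The spokes form a spanning tree, so the vectors of the rim edges and the $f_w$ form a basis of $V$. Let $\tau_v\in V$ be the constant term of the Laurent expansion of \eqref{eq:restriction} at $a_v$. The vectors $s_v$ and $\tau_v$ span the tangent line to the hub at $a_v$.

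For a set $A$ of rim vertices, let $U_A\subseteq V$ be the span of the lines $L_v$ with $v\in A$. As in \cite{GKV23}, we write $\delta(A)$ for the set of edges meeting $A$, and $r^*$ for the cographic rank function.

\begin{lemma}\label{lem:rank}
Let $A$ be a set of rim vertices.
\begin{enumerate}[(a)]
\item We have $\dim U_A=r^*(\delta(A))=|\delta(A)|-|A|$, and the rim edges in $\delta(A)$ give a basis of $U_A$.
\item If the rim contains a path on $l+1$ vertices outside $A$, then any $l$ of the vectors $\tau_v$ with $v\in A$ are independent modulo $U_A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The nodes realize the cographic matroid, and the complement of $A$ is connected through the hub. So the dimension is given by \cite[Lemma~3.2]{GKV23}. The rim edges in $\delta(A)$ span $U_A$, and there are $|\delta(A)|-|A|$ of them.

(b) Let $p$ be a polynomial of degree less than $l$. Consider $p(u)\,du/\prod(u-a_v)$, with the product taken over the path. Its residues at the $a_v$ sum to zero, so it extends to a differential on $C$ with no residue at rim edges outside the path. This differential annihilates $U_A$. For $v\in A$, its value on $\tau_v$ is $p(a_v)$ times a non-zero constant, and $l$ such values can be prescribed freely.
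\end{proof}

\begin{example}\label{ex:pentagon}
Let $Y$ be a rim cycle of length $5$. Then $\dim U_Y=5$. The nodes $s_1,\dots,s_5$ are a hyperplane section of the pentagon of lines, and they form a circuit with relation $\sum s_i=0$, as for the cycles in \cite[Section~3]{GKV23}. If the rim has a second cycle, then any four of $\tau_1,\dots,\tau_5$ are independent modulo $U_Y$.
\end{example}

\subsection{The Normal Bundle}

Put $E=N_C(-1)$. This bundle has rank $g-2$ and determinant $\omega_C^3$, so its slope is $\mu=6(g-1)/(g-2)$. The Euler sequence gives a map $V\otimes\cO_C\to E$. We denote the pull-backs of $E$ to $R$ and $L_v$ by $E_R$ and $E_v$. The next lemma holds for any nodal curve in $\P(V)$; part (a) is due to \cite{HH85}.

\begin{lemma}\label{lem:node}
\begin{enumerate}[(a)]
\item On the normalization, $E^\vee$ pulls back to the sheaf of $V^\vee$-valued functions $h$ such that $h(x)$ annihilates $\TT_x$ for all $x$.
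\item At a node $x$ we have $E|_x=V/\TT_x\oplus\ell_x$ for a line $\ell_x$ with the following property. Let $z$ be a uniformizer on either branch, and let $x$ and $y\in V$ span the tangent line of the other branch. Then $y/z$ is a regular section of $E$ on the first branch, and its value at $x$ spans $\ell_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only the nodes need attention. Choose such a vector $y$ for each branch. Take affine coordinates $z_1,z_2,\dots$ centered at $x$ in which these vectors give $\partial/\partial z_1$ and $\partial/\partial z_2$. The curve has local equations $f$ and $z_j-f_j$ for $j\geq3$. Here $f$ and $f_j$ are power series in $z_1,z_2$ of order at least $2$, and $f$ has quadratic part $z_1z_2$. Subtracting multiples of $f$, we may assume that no $f_j$ contains the monomial $z_1z_2$.

On the first branch $z_2=O(z_1^2)$. The forms $df/z_1$ and $d(z_j-f_j)$ are a basis of its conormal bundle, with values $dz_2$ and $dz_j$ at $x$. This proves (a). On this branch, $z_1^{-1}\partial/\partial z_2$ sends $f$ to $1+O(z_1)$ and the other equations to $O(z_1)$. By symmetry, $z_2^{-1}\partial/\partial z_1$ on the second branch has the same value at $x$. This proves (b).
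\end{proof}

By Lemma~\ref{lem:rank}, the vectors $s_{i-1},s_{i+1},\tau_i$ are independent modulo $U_{\{i\}}$. Lemma~\ref{lem:node} therefore gives a split exact sequence
\begin{equation}\label{eq:line}
0\longrightarrow \cP_i=\cP_i^-\oplus\cP_i^+\oplus\cP_i^\tau\longrightarrow E_i\longrightarrow T_i\otimes\cO\longrightarrow0,
\end{equation}
where $T_i=V/(U_{\{i-1,i,i+1\}}+\C\tau_i)$. The three summands are copies of $\cO(1)$. They consist of the multiples of $s_{i-1}$, $s_{i+1}$ and $\tau_i$ with at most a simple pole at $e_{i-1}$, $e_i$ and $s_i$, respectively. The fiber of a summand is $\ell_x$ at its own node $x$, and is spanned by the class of its vector elsewhere. Let $P_i\subseteq E|_{s_i}$ be the fiber of $\cP_i$ at the spoke.

On the hub, put $\Sigma_j=H^0(R,E_R^\vee\otimes\cO_{\P^1}(j))$. An element is a $V^\vee$-valued polynomial $h(t)$ of degree at most $j$. Write $h_i(t)=e_i(h(t))$, and let $\Phi_h(t,u)\,du$ be the restriction \eqref{eq:restriction} of $h(t)$. By Lemma~\ref{lem:node}, such a polynomial lies in $\Sigma_j$ if and only if
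\begin{enumerate}[(S1)]
\item $\Phi_h$ and $\partial_u\Phi_h$ vanish identically on the diagonal $u=t$,
\item $h_i(a_i)=h_i(a_{i+1})=0$ for every rim edge,
\item $\Phi_h(b_w,b_w')=\Phi_h(b_w',b_w)=0$ for every loop.
\end{enumerate}
When evaluating $\Phi_h$, we always substitute $t$ first. Comparing poles in $\partial_u\Phi_h(t,t)=0$ shows that (S1) implies
\begin{equation}\label{eq:div}
(t-a_i)^2\mid h_i-h_{i-1}\qquad\text{and}\qquad \pi_w(t)^2\mid f_w(h(t)).
\end{equation}
In particular, the values in (S3) are finite. By Lemma~\ref{lem:node}~(b), an element $h\in\Sigma_j$ annihilates $\ell_{s_i}$ if and only if $h_i'(a_i)=0$. Hence it annihilates $P_i$ if and only if
\begin{equation}\label{eq:P}
h_{i-2}(a_i)=h_{i+1}(a_i)=h_i'(a_i)=0.
\end{equation}
We also note that $\Sigma_2=0$. Indeed, the derivative of a quadratic polynomial takes opposite values at its two roots. Since the rim cycles are odd, (S2) and \eqref{eq:div} force $h=0$.

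\subsection{Subsheaves}

For a coherent subsheaf $\cF\subseteq E$, let $r$ be its rank on the hub and $r_v$ its rank on $L_v$. Put
$$q=g-2-r,\qquad \deg\cF=\chi(\cF)+(g-1)r,\qquad \xi=6r+6-\deg\cF .$$
Then
\begin{equation}\label{eq:xi}
\mu r-\deg\cF=\xi-\frac{6q}{g-2}.
\end{equation}
We call $E$ and $N_C$ \emph{stable} if \eqref{eq:xi} is positive whenever $\cF$ has the same rank $r$ on all components and $0<r<g-2$.

We say that $\cF$ is \emph{saturated} if $E/\cF$ has no non-zero subsheaf of finite support. Saturating preserves the ranks and does not lower the degree. A saturated subsheaf is given by subbundles $F_R\subseteq E_R$ and $F_v\subseteq E_v$. Suppose that all $r_v$ are equal. For a rim edge $e=vv'$ let $\varepsilon_e=\dim(F_v|_e+F_{v'}|_e)-r_v$, and put
$$c=\sum_v(3-\deg F_v)+\sum_e\varepsilon_e .$$
Let $\cQ\subseteq E_R^\vee$ be the sheaf of sections that annihilate $F_R$ and whose value at each $a_v$ annihilates $F_v|_{s_v}$. It has rank $q$. Put $H_j=H^0(\cQ\otimes\cO_{\P^1}(j))\subseteq\Sigma_j$.

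\begin{lemma}\label{lem:inequality}
If $\cF$ is saturated and all $r_v$ are equal, then for every $j$ we have
$$\xi\geq c+(j-5)q-\dim H_j .$$
\end{lemma}
\begin{proof}
The number $\chi(\cF)$ equals $\chi(F_R)+\sum\chi(F_v)$ minus, for each node, the dimension of the sum of the two fibers there. At a loop this dimension is at least $r$. At the spoke $s_v$, write it as $r+\varepsilon_v$. We obtain
$$\deg\cF\leq\deg F_R+\sum_v\deg F_v-\sum_e\varepsilon_e-\sum_v\varepsilon_v .$$
Also $\deg\cQ=\deg F_R-\deg E_R-\sum_v\varepsilon_v$. Hence $\xi+6q=\deg E-\deg\cF\geq c-\deg\cQ$. Finally, $\dim H_j\geq\deg\cQ+(j+1)q$ by Riemann--Roch.
\end{proof}

\section{Sections on the Hub}\label{sec:hub}

Throughout this section, $g=5m+\gamma$ with $m\geq2$ and $0\leq\gamma\leq4$. Let $\zeta$ be a primitive fifth root of unity, and let $\theta_1,\dots,\theta_m\in\C$ be algebraically independent over $\Q$.

\begin{definition}
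The curve $C_g$ is the hub curve with $m$ pentagons $Y_1,\dots,Y_m$ and $\gamma$ loops in which vertex $i$ of $Y_l$ is attached at $\zeta^i\theta_l$, and $(b_w,b_w')=(w,\zeta w)$ for $1\leq w\leq\gamma$.
\end{definition}

For $Y=Y_l$ put $\Pi_Y(u)=u^5-\theta_l^5$. We write $h_Y$ for the tuple $(h_1,\dots,h_5)$ belonging to $Y$. For a set $I$ of pentagons, $\Sigma_j(I)$ is the space of all $h\in\Sigma_j$ with $h_Y=0$ for $Y\notin I$. Taking $h_i=\Pi_Y$ on all edges of $Y$, and all other coordinates zero, defines an element $z_Y\in\Sigma_5(\{Y\})$ with $\Phi_{z_Y}=0$. We call $h$ \emph{null on $Y$} if $h_Y=0$ and $\Phi_h(a_v,a_{v'})=0$ for all distinct $v,v'\in Y$.

The following proposition is the goal of this section.

\begin{proposition}\label{prop:hub}
The following hold on $C_g$.
\begin{enumerate}[(a)]
\item We have $\Sigma_5(\emptyset)=0$. Moreover, $\dim\Sigma_6(\emptyset)\leq1$, with equality only if $\gamma=4$.
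\item If $I\neq\emptyset$, then $\dim\Sigma_5(I)=15|I|-6$.
\item No non-zero element of $\Sigma_6(\emptyset)$ is null on a pentagon.
\item If $h\in\Sigma_5(\{Y\})$ is null on a pentagon $Y'\neq Y$, then $h\in\C z_Y$.
\end{enumerate}
\end{proposition}

We begin with two interpolation lemmas. For $v\in Y$, let $\widehat P_v\subseteq E|_{s_v}$ be the span of $P_v$ and the image of $U_Y$. By Example~\ref{ex:pentagon}, it has dimension $4$.

\begin{lemma}\label{lem:hermite}
Let $Y$ be a pentagon.
\begin{enumerate}[(a)]
\item The tuples $h_Y$ of degree at most $5$ satisfying \textup{(S2)} and \eqref{eq:div} form a space of dimension $15$. If $h\in\Sigma_5$ annihilates $P_v$ for all $v\in Y$, then $h_Y=0$.
\item If $h\in\Sigma_6$ annihilates $\widehat P_v$ for all $v\in Y$, then $h_Y=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The conditions say that $h_i$ vanishes at $a_i$ and $a_{i+1}$, and that $h_i'(a_i)=h_{i-1}'(a_i)$. The fifteen numbers in \eqref{eq:P} prescribe the derivatives of $h_i$ at $a_i,a_{i+1}$ and its values at $a_{i-1},a_{i+2}$. By Hermite interpolation, each choice of these numbers comes from exactly one tuple.

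(b) Each $h_i$ vanishes at all five points, and doubly at two of them.
\end{proof}

Any three of the polynomials $\pi_w=u^2-(1+\zeta)wu+\zeta w^2$ with $1\leq w\leq4$ are linearly independent, by the Vandermonde determinant. Hence no map $\P^1\to\P^1$ of degree $2$ has three of the pairs $\{w,\zeta w\}$ among its fibers.

\begin{lemma}\label{lem:eight}
The eight points $(w,\zeta w)$ and $(\zeta w,w)$ with $1\leq w\leq 4$ impose independent conditions on polynomials $\Psi(t,u)$ of bidegree at most $(3,1)$.
\end{lemma}
\begin{proof}
These polynomials form a space of dimension $8$. Suppose that $\Psi\neq0$ vanishes at all eight points. Its zero set consists of the graph of a map $\rho\colon\P^1\to\P^1$ of some degree $d\leq 3$ and at most $3-d$ lines $t=\text{const}$. Each such line contains at most one of the points. So $\rho$ has at least $d+1$ cycles of length $2$, and in particular $d>0$.

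If $d\geq2$, then $\rho\circ\rho$ has $d^2+1$ fixed points and $\rho$ has $d+1$, counted with multiplicity. This leaves at most $(d^2-d)/2\leq d$ cycles of length $2$. If $d=1$, then $\rho$ is an involution, since it has such a cycle. Its graph contains six of the points, so it exchanges three of the pairs. This contradicts the observation above.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hub}]
(a) Elements of $\Sigma_j(\emptyset)$ take values in $H^0(\omega_{\bar R})$. For $\gamma\leq1$, condition (S1) forces $h=0$. For $\gamma=2$, it says that $f_1(h(t))\pi_2(u)+f_2(h(t))\pi_1(u)$ is proportional to $(u-t)^2$ for every $t$. A pencil of quadratic polynomials contains at most two squares up to scaling, so again $h=0$.

For $\gamma=3,4$, the curve $\bar R$ has no map of degree $2$ to $\P^1$, so $\omega_{\bar R}$ embeds it. For $\gamma=3$ the image is a plane quartic. For $\gamma=4$ it is an integral sextic, which by Riemann--Roch lies on a quadric and on a cubic not containing the quadric. It is therefore their complete intersection. The twisted conormal bundle pulls back to $\cO_{\P^1}(-12)$ or to $\cO_{\P^1}(-6)\oplus\cO_{\P^1}(-12)$, respectively. By Lemma~\ref{lem:node}~(a), $\Sigma_j(\emptyset)$ is the space of sections of this bundle twisted by $\cO_{\P^1}(j)$.

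(b) Consider the polynomials $h$ of degree at most $5$ that vanish on the pentagons outside $I$ and satisfy (S2) and \eqref{eq:div}. By Lemma~\ref{lem:hermite}, they form a space of dimension $15|I|+2\gamma$. For such $h$, both $\Phi_h(t,t)$ and $\partial_u\Phi_h(t,t)$ are polynomials. Since $\Phi_h=O(u^{-2})$ at infinity, their degrees are at most $3$ and $2$, and the coefficient of $t^2$ in the second is $-2$ times the coefficient of $t^3$ in the first. So (S1) amounts to six linear conditions, and (S3) to $2\gamma$ more.

It suffices to show that these $6+2\gamma$ conditions are independent on the $15$-dimensional subspace where only the coordinates of one pentagon $Y\in I$ are non-zero. There, the map $h\mapsto\Phi_h$ has kernel $\C z_Y$. If (S1) holds, then
$$\Phi_h=(t-u)^2\,\Psi(t,u)/\Pi_Y(u)$$
with $\Psi$ of bidegree at most $(3,1)$. Thus the solutions of (S1) form a space of dimension at most $9$. It follows that the six conditions are independent and that every $\Psi$ occurs. Lemma~\ref{lem:eight} now applies to (S3).

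(c) Suppose that $h\neq0$ is null on $Y$, so that $\gamma=4$. For $v\in Y$ we have $h(a_v)\neq0$, because otherwise $h/(t-a_v)\in\Sigma_5(\emptyset)$. The differential $h(a_v)$ vanishes doubly at $a_v$ and also at the other four points. Hence it is a non-zero multiple of $(u-a_v)\Pi_Y(u)\,du/\prod_w\pi_w(u)$. Its residues at $b_1$ and $b_1'$ are non-zero and opposite. Comparing two vertices $v,v'$, we find that $(u-a_v)/(u-a_{v'})$ takes the same value at $b_1$ and $b_1'$, which is impossible.

(d) For $v\in Y'$, the polynomial $\Phi_h(t,a_v)$ has degree at most $5$, a double root at $a_v$, and four further roots. So it is zero. Therefore
$$\Phi'(t,u)=\Phi_h(t,u)\,\Pi_Y(u)/\Pi_{Y'}(u)$$
has poles only where $u$ is one of the points $b_w,b_w'$. The function $\Pi_Y/\Pi_{Y'}$ is regular at infinity and takes equal values at $b_w$ and $b_w'$. So $\Phi'(t,u)\,du$ is a polynomial in $t$ with values in $H^0(\omega_{\bar R})$, and it satisfies (S1) and (S3). By (a) it vanishes. Thus $\Phi_h=0$ and $h\in\C z_Y$.
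\end{proof}

\section{Stability}\label{sec:stability}

We first prove stability on $C_g$, keeping the notation of Section~\ref{sec:hub}. Thus $n=5m\geq10$. Choose a field automorphism of $\C$ that fixes $\zeta$ and maps
$$\theta_1\mapsto\theta_2\mapsto\dots\mapsto\theta_m\mapsto\zeta\theta_1 .$$
Together with the corresponding permutation of the basis of $V$, it defines a semilinear automorphism $\sigma$ of $\P(V)$ that preserves $C_g$. It permutes the lines transitively, and likewise the rim edges. It acts on subsheaves of $E$, preserves Euler characteristics, and respects \eqref{eq:line}.

There are two steps. We verify the stability inequality for $\sigma$-invariant subsheaves, and we then show that $E$ is not a direct sum of several translates of one subsheaf.

\subsection{Invariant Subsheaves}

\begin{proposition}\label{prop:invariant}
Every non-zero $\sigma$-invariant subsheaf $\cF\subseteq E$ satisfies $\xi\geq 6q/(g-2)$. The inequality is strict if $q>0$.
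\end{proposition}
\begin{proof}
We may assume that $\cF$ is saturated. By invariance, the numbers $r_v$, $\deg F_v$, $\varepsilon=\varepsilon_e$ and $p=\operatorname{rk}(F_v\cap\cP_v)$ do not depend on $v$ or $e$. By \eqref{eq:line}, $d=p-\deg F_v$ is non-negative, and $c=n(3-p+d+\varepsilon)$.

Lemma~\ref{lem:hermite}~(a) and Proposition~\ref{prop:hub}~(a) show that $\Sigma_5$ injects into $\bigoplus_vP_v^\vee$. Elements of $H_5$ annihilate a $p$-dimensional subspace of each $P_v$, so $\dim H_5\leq n(3-p)$. Lemma~\ref{lem:inequality} gives $\xi\geq n(d+\varepsilon)$. Since $6q/(g-2)\leq6$, we may assume that $d=\varepsilon=0$.

The $F_v$ now agree at all rim nodes, and $c=n(3-p)$. Moreover, $F_v\cap\cP_v$ is a constant subbundle of $\cO(1)^3$, and the quotient of $F_v$ by it is $W_v\otimes\cO$ for a subspace $W_v\subseteq T_v$. By invariance, the hypothesis of each of the next two claims holds for all $v$ or for none.

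\emph{Claim 1:} If $F_v$ meets $\cP_v^-\oplus\cP_v^+$ non-trivially, then $\dim(F_v|_{s_v}\cap\widehat P_v)=p+1$.

The image of $U_Y$ in $T_i$ is the line spanned by $s_{i-2}\equiv-s_{i+2}$, and $\widehat P_i$ is its preimage in $E|_{s_i}$. So we must show that $W_v$ contains this line, and by invariance one vertex suffices. Suppose that $F_i\cap(\cP_i^-\oplus\cP_i^+)$ has a non-zero component in $\cP_i^-$. At the node $e_i$, the fiber of $\cP_i^+$ is $\ell_{e_i}$, which lies in $\cP_{i+1}$. Projecting $F_i|_{e_i}=F_{i+1}|_{e_i}$ to $T_{i+1}$ therefore gives $s_{i-1}\in W_{i+1}$. A non-zero component in $\cP_i^+$ gives $s_{i+1}\in W_{i-1}$ in the same way.

\emph{Claim 2:} If $F_v\cap\cP_v\not\subseteq\cP_v^-\oplus\cP_v^+$, then every $h\in H_j$ with $h_Y=0$ is null on $Y$.

For an edge $e$ of $Y$, project $E|_e$ to $V/U_Y$ by sending $\ell_e$ to zero. Let $K_e$ be the image of the common fiber of the $F_v$ at $e$. If $v$ is an end of $e$, then $K_e$ contains $\tau_v$ by hypothesis, and $K_e/\C\tau_v$ is the image of $W_v$. Thus the two edges at $v$ give the same space $K_e$. So $K_e$ is constant around $Y$ and contains all five $\tau_{v'}$. Consequently, $F_v|_{s_v}$ contains a vector of $\tau_{v'}+\widehat P_v$ for every $v'\neq v$ in $Y$. Since $h_Y=0$, the section $h$ annihilates $\widehat P_v$. It therefore annihilates $\tau_{v'}$ at $t=a_v$, that is, $\Phi_h(a_v,a_{v'})=0$.

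There are now three cases. Suppose first that $p=0$. By Proposition~\ref{prop:hub}~(b), $\dim H_5\leq3n-6$, so $\xi\geq6$. This suffices if $r>0$. If $r=0$, then $\deg\cF=-nr_v<0$, so $\xi>6$.

Next, suppose that $p=1$ and Claim~2 applies. Evaluation on the spaces $P_v$ with $v\notin Y_1$ maps $H_5$ to a space of dimension $2(n-5)$. An element of the kernel lies in $\Sigma_5(\{Y_1\})$ and is null on $Y_2$. By Proposition~\ref{prop:hub}~(d), we get $\dim H_5\leq2n-9$. Hence $\xi\geq9$.

In all other cases Claim~1 applies. Put $\kappa=\dim(H_6\cap\Sigma_6(\emptyset))$. Lemma~\ref{lem:hermite}~(b) gives $\dim H_6\leq n(3-p)+\kappa$, so Lemma~\ref{lem:inequality} yields
$$\xi\geq q-\kappa .$$
If $\kappa=0$ we are done, since $g-2>6$. Otherwise $\kappa=1$, $q>0$ and $g\geq14$, so it is enough to prove $\xi>q/2$. This is clear for $q\geq3$. By Proposition~\ref{prop:hub}~(c), the hypothesis of Claim~2 fails, so $p\leq2$ and $c\geq10$. For $q\leq2$, Lemma~\ref{lem:inequality} with $j=2$ then gives $\xi\geq10-3q\geq4$.
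\end{proof}

\subsection{Direct Summands}

A vector $y\in U_Y$ defines a section of $E$ along the five lines of $Y$. We call these the \emph{internal sections} of $Y$.

\begin{lemma}\label{lem:idempotent}
An idempotent endomorphism $\psi$ of $E$ either fixes the internal sections of all pentagons or kills all of them.
\end{lemma}
\begin{proof}
On each line, $\psi$ preserves $\cP_i$ and acts by constant matrices on $\cP_i\cong\cO(1)^3$ and on $T_i$. By Example~\ref{ex:pentagon}, the vectors $s_{i-1},\tau_i,s_{i+2},\tau_{i+1}$ are independent modulo $\TT_{e_i}$. So the fibers of $\cP_i$ and $\cP_{i+1}$ at $e_i$ meet exactly in $\ell_{e_i}$. Hence $\psi$ acts on this line by a scalar $\lambda_i\in\{0,1\}$, and by the same scalar on $\cP_i^+$ and $\cP_{i+1}^-$.

Evaluating $\cP_i^-$ at $e_i$ shows that $s_{i-1}\in T_{i+1}$ has eigenvalue $\lambda_{i-1}$. Evaluating $\cP_{i+2}^+$ at $e_{i+1}$ shows that $s_{i+3}\in T_{i+1}$ has eigenvalue $\lambda_{i+2}$. By the circuit relation of Example~\ref{ex:pentagon}, these two non-zero classes are opposite. So all $\lambda_i$ on a pentagon $Y$ have a common value $\lambda_Y$.

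The image of $U_Y$ in $E|_{e_i}$ is spanned by the eigenvectors $s_{i-1}$ and $s_{i+2}$. Thus, for $y\in U_Y$, the section $(\psi-\lambda_Y)y$ vanishes at two points on each line of $Y$. By \eqref{eq:line}, it is zero.

It remains to compare different pentagons. Let $I$ and $I'$ be the sets of pentagons with $\lambda_Y=1$ and $\lambda_Y=0$. The space $\Sigma_5$ is spanned by elements that annihilate the image of $\psi$ or its kernel. If $h$ annihilates the image and $Y\in I$, then each entry of $h_Y$ is a constant multiple of $\Pi_Y$. By \eqref{eq:div}, the five constants agree. Subtracting multiples of the $z_Y$, we see that $h\in\Sigma_5(I)+\Sigma_5(I')$. The same holds if $h$ annihilates the kernel. If $I$ and $I'$ were both non-empty, Proposition~\ref{prop:hub}~(b) would give $15m-6\leq15m-12$.
\end{proof}

\begin{theorem}\label{thm:pentagons}
For every $g\geq 10$, the normal bundle of the canonically embedded nodal curve $C_g$ is stable.
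\end{theorem}
\begin{proof}
Fix a rational number $0<\epsilon<1/(n(g-2)^2)$. For subsheaves $\cF\subseteq E$ put
$$\varphi(\cF)=\mu r-\deg\cF+\epsilon\sum_v(r-r_v).$$
This function is modular: $\varphi(\cF+\cF')+\varphi(\cF\cap\cF')=\varphi(\cF)+\varphi(\cF')$. Its values are discrete and bounded below, and $\varphi(0)=\varphi(E)=0$.

Every other invariant subsheaf has $\varphi>0$. For $q>0$, Proposition~\ref{prop:invariant} gives $\mu r-\deg\cF\geq1/(g-2)$, which outweighs the last term. For $q=0$, both $\mu r-\deg\cF$ and the last term are non-negative, and they vanish together only if $\cF=E$.

The minimizers of $\varphi$ are saturated, and they are closed under sums, intersections and $\sigma^{\pm1}$. The largest minimizer is invariant, so the minimum is $0$. If $E$ is not stable, there is therefore a minimizer different from $0$ and $E$. Choose a minimal such $\cF$.

The sum of all translates $\sigma^j\cF$ is a non-zero invariant minimizer, so it equals $E$. Take a maximal family of translates whose sum is direct. Every other translate meets this sum in a non-zero minimizer, and so is contained in it by minimality. Thus $E$ is a direct sum of at least two translates of $\cF$. By Lemma~\ref{lem:idempotent}, applied to the projections, exactly one summand contains all internal sections. But this property is preserved by $\sigma$, which is a contradiction.
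\end{proof}

\subsection{Genus Nine}

The argument above needs two pentagons. In genus $9$ we use a \emph{wheel} instead, by which we mean a hub curve with one rim cycle of length $9$ and no loops.

\begin{proposition}\label{prop:nine}
Every wheel has stable normal bundle.
\end{proposition}
\begin{proof}
At the spoke $s_i$, the fibers of $\cP_i^-$ and $\cP_i^+$ define, up to scaling, the functionals $\alpha_i(h)=h_{i-2}(a_i)$ and $\beta_i(h)=h_{i+1}(a_i)$ on $\Sigma_3$.

\emph{Claim:} For every $i$, the functional $\beta_i$ and the six functionals $\alpha_v,\beta_v$ with $v\in\{i+1,i+2,i+3\}$ form a basis of $\Sigma_3^\vee$.

The bundle $E_R$ has rank $7$ and degree $21$, so $\dim\Sigma_3\geq7$. Take $i=2$ and suppose that all seven functionals vanish on $h$. Then $h_3$ has the four roots $a_2,\dots,a_5$, so $h_3=0$. Using \eqref{eq:div}, each of $h_2,h_1$ and $h_4,h_5,h_6$ in turn has four roots counted with multiplicity, and so vanishes. By (S1),
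$$\Phi_h=\frac{(t-u)^2\,\Psi(t)}{(u-a_7)(u-a_8)(u-a_9)(u-a_1)},\qquad\deg\Psi\leq1 .$$
The residues at $a_7$ and $a_1$ are $h_7$ and $-h_9$, which vanish at $a_8$ and $a_9$, respectively. Hence $\Psi=0$ and $h=0$. This proves the claim.

Let $\cF$ be saturated of rank $r$ on all components, with $0<r<7$. Let $Z\subseteq\Sigma_3^\vee$ be the annihilator of $H_3$, and put $z=\dim Z$. Since $\Sigma_2=0$, we have $\dim H_3\leq q\leq6$, so $z\geq1$.

Let $\Gamma_i$ be the space of sections of $E$ on $L_{i-1}\cup L_i\cup L_{i+1}$ that lie in the $F_v$ and vanish at the outer nodes $e_{i-2}$ and $e_{i+1}$. Put $n_i=\dim\Gamma_i$. Counting conditions gives
$$n_i\geq\deg F_{i-1}+\deg F_i+\deg F_{i+1}-\varepsilon_{e_{i-1}}-\varepsilon_{e_i}-r .$$
Summing over $i$, we get $\sum n_i\geq3(27-c)-9r$. Lemma~\ref{lem:inequality} with $j=3$ now yields
\begin{equation}\label{eq:nine}
\xi\geq q-1+z-\tfrac13\textstyle\sum_i n_i .
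\end{equation}

Let $\phi\in\Gamma_i$. On the two outer lines it has a zero, so it lies in $\cP_{i\pm1}$. On $L_i$, its constant image in $T_i$ therefore lies both in the span of $s_{i-2},\tau_{i-1}$ and in the span of $s_{i+2},\tau_{i+1}$. These four classes are independent, by Lemma~\ref{lem:rank} with $A=\{i-2,\dots,i+2\}$ and $l=3$. So on the three lines $\phi$ lies in $\cP_{i-1}^+$, $\cP_i$ and $\cP_{i+1}^-$. Its component in $\cP_i^\tau$ vanishes at both rim nodes, and hence is zero.

We can thus write $\phi=\phi^-+\phi^+$. Here $\phi^-$ lies in $\cP_{i-1}^+$ and $\cP_i^-$ and vanishes at $e_{i-2},e_i$, while $\phi^+$ lies in $\cP_i^+$ and $\cP_{i+1}^-$ and vanishes at $e_{i-1},e_{i+1}$. Each of them is either zero or non-zero at both of its spokes. Evaluating at $s_i$ gives $n_i\leq\dim(Z\cap\langle\alpha_i,\beta_i\rangle)$. Moreover, if $\phi\neq0$, then $Z$ contains $\beta_{i-1}$ when $\phi^-\neq0$, and $\beta_i$ otherwise.

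By the claim, $n_{i+1}+n_{i+2}+n_{i+3}\leq z$ for all $i$, with strict inequality if $\beta_i\in Z$. So $\sum n_i<3z$ if some $n_i$ is positive. The same holds if all $n_i$ vanish, because $z\geq1$. As $\xi$ is an integer, \eqref{eq:nine} gives $\xi\geq q>6q/7$.
\end{proof}

\section{Smooth Curves of Given Gonality}\label{sec:smooth}

Let $\cM^1_{g,k}\subseteq\cM_g$ be the locus of curves of gonality at most $k$. It is closed and irreducible, and its general member has gonality $k$ when $k\leq\lfloor(g+3)/2\rfloor$; see \cite[Chapter~XXI]{ACG11}.

\begin{lemma}\label{lem:closure}
The closure of $\cM^1_{g,5}$ in $\overline{\cM}_g$ contains $C_g$ for $g\geq10$, and it contains a wheel for $g=9$.
\end{lemma}
\begin{proof}
Suppose that a stable curve has a finite map of degree $5$ to $\P^1$ that is unramified on both branches of every node. Near a node the cover has the form $y^2=x^2$ over a disc. Replacing it by $y^2=x^2-\epsilon$ does not change the cover near the boundary of the disc. So such a curve is a limit of smooth covers of degree $5$. It suffices to write our curves as limits of curves of this kind.

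For $C_g$, start from $\bar R$. For $1\leq l\leq m$ and $1\leq j\leq5$, glue $\zeta^j\theta_l(1+j\epsilon)$ to $\zeta^{j+1}\theta_l(1+j\epsilon)$. The map $u\mapsto u^5$ descends to the resulting curve. As $\epsilon\to0$, two marked points collide at each $\zeta^j\theta_l$ and move onto a new rational component. These components form the pentagons, so the stable limit is $C_g$.

For $g=9$, choose $a_1,a_3,a_4,a_6,a_7,a_9$ with distinct non-zero squares, and put $a_{j+1}=-a_j$ for $j=1,4,7$. For these $j$, glue $a_j+\epsilon$ to $-a_j-\epsilon$ on $\P^1$. For $i=3,6,9$, attach a copy of $\P^1$ at the three points $a_{i-1},a_i,a_{i+1}$. The map $u\mapsto u^2$ extends by an isomorphism on each attached component, which gives total degree $5$. The stable limit as $\epsilon\to0$ is a wheel.
\end{proof}

\begin{theorem}\label{thm:main}
Let $g\geq4$ and $3\leq k\leq\lfloor (g+3)/2\rfloor$. The normal bundle of a general canonical curve of genus $g$ and gonality $k$ is stable if and only if $k\geq5$.
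\end{theorem}
\begin{proof}
We first recall the known obstruction. The spans of the divisors in the pencil form a $\P^{k-2}$-bundle $X\to\P^1$, whose image is a scroll of degree $g-k+1$. By adjunction, the subsheaf $N_{C/X}(-1)\subseteq N_C(-1)$ has rank $k-2$ and degree $4g-4-k(g-k-1)$. Its slope is $g+8$ for $k=3$. It is $8$ for $k=4$, where $g\geq5$. In both cases this is at least $\mu$.

Now let $k\geq5$, so that $g\geq7$. For $g=7,8$ we have $\cM^1_{g,k}=\cM_g$, and the general curve has stable normal bundle by \cite{AFO16} and \cite{Bru17}.

Let $g\geq9$. By Lemma~\ref{lem:closure}, there is a stable curve over a discrete valuation ring whose special fiber is $C_g$ or a wheel, and whose geometric generic fiber is smooth of gonality at most $5$. The relative dualizing sheaf embeds this family. The relative normal sheaf is locally free and restricts to the normal bundle on each fiber.

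Suppose that $N(-1)$ is not stable on the geometric generic fiber. After a finite base change, the generic fiber carries a subbundle of rank $r$ and degree at least $\mu r$, with $0<r<g-2$. Extend the quotient to a flat quotient over the base. Its kernel on the special fiber has rank $r$ on every component and has the same Euler characteristic as the subbundle. This contradicts Theorem~\ref{thm:pentagons} or Proposition~\ref{prop:nine}.

Thus the open set of non-hyperelliptic curves with stable normal bundle meets $\cM^1_{g,5}\subseteq\cM^1_{g,k}$. Since $\cM^1_{g,k}$ is irreducible, it contains the general member.
\end{proof}

\begin{remark}\label{rem:double}
The word ``general'' cannot be dropped, however large the gonality. Let $C\to B$ be a double cover, where $B$ has genus $b\geq2$ and $C$ has genus $g\geq4b+1$. By the Castelnuovo--Severi inequality, the gonality of $C$ is twice that of $B$. The lines spanned by the fibers form a ruled surface $S\to B$, on which $C^2=4g-8b+4$. So $N_{C/S}(-1)$ has degree $2g-8b+6\geq8>\mu$, and $N_C$ is unstable.
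\end{remark}

\begin{thebibliography}{CFHR99}

\bibitem[ACG11]{ACG11} E.~Arbarello, M.~Cornalba, and P.~Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem[AFO16]{AFO16} M.~Aprodu, G.~Farkas, and A.~Ortega, \emph{Restricted Lazarsfeld--Mukai bundles and canonical curves}, Development of moduli theory---Kyoto 2013, Adv. Stud. Pure Math. 69, 2016. arXiv:1410.0857.

\bibitem[BE91]{BE91} D.~Bayer and D.~Eisenbud, \emph{Graph curves}, Adv. Math. \textbf{86} (1991), 1--40.

\bibitem[Bru17]{Bru17} G.~Bruns, \emph{The normal bundle of canonical genus 8 curves}, arXiv:1703.06213, 2017.

\bibitem[CFHR99]{CFHR99} F.~Catanese, M.~Franciosi, K.~Hulek, and M.~Reid, \emph{Embeddings of curves and surfaces}, Nagoya Math. J. \textbf{154} (1999), 185--220.

\bibitem[CHM88]{CHM88} C.~Ciliberto, J.~Harris, and R.~Miranda, \emph{On the surjectivity of the Wahl map}, Duke Math. J. \textbf{57} (1988), 829--858.

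\bibitem[CLV22]{CLV22} I.~Coskun, E.~Larson, and I.~Vogt, \emph{Stability of normal bundles of space curves}, Algebra Number Theory \textbf{16} (2022), 919--953.

\bibitem[CLV26a]{CLV26a} I.~Coskun, E.~Larson, and I.~Vogt, \emph{The normal bundle of a general canonical curve of genus at least 7 is semistable}, J. Eur. Math. Soc. \textbf{28} (2026), 333--358.

\bibitem[CLV26b]{CLV26b} I.~Coskun, E.~Larson, and I.~Vogt, \emph{Stability of natural bundles on curves}, arXiv:2602.03944, 2026.

\bibitem[Fon25a]{Fon25a} H.~Fontana, \emph{The Harder--Narasimhan filtration of a trigonal canonical curve}, arXiv:2505.14907, 2025.

\bibitem[Fon25b]{Fon25b} H.~Fontana, \emph{Tetragonal canonical curves}, arXiv:2512.16191, 2025.

\bibitem[GKV23]{GKV23} A.~Geiger, K.~K\"uhn, and R.~Vlad, \emph{Graph curve matroids}, arXiv preprint, 2023.

\bibitem[HH85]{HH85} R.~Hartshorne and A.~Hirschowitz, \emph{Smoothing algebraic space curves}, Algebraic geometry, Sitges 1983, Lecture Notes in Math. 1124, Springer, 1985, 98--131.

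\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second ed., Cambridge University Press, 2010.

\end{thebibliography}

\end{document}
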